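\documentclass[a4paper,12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[top=1.5in, bottom=1in, left=0.9in, right=0.9in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def \R {\mathbb R}
\def \C {\mathbb C}
\def \Z {\mathbb Z}
\def \B {\mathbb B}
\def \Ric {\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}

\title[Second-Chern-Einstein metrics through conifold transitions]{Second-Chern-Einstein metrics\\ through conifold transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

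\begin{abstract}
We prove that the non-K\"ahler threefolds obtained by a conifold transition from a simply connected Calabi-Yau threefold with $b_2=1$ carry Hermitian metrics whose first and second Chern-Ricci curvatures both vanish, and whose Chern connection has holonomy $\mathrm{SU}(3)$. In particular, such metrics exist on the connected sum of $k$ copies of $S^3\times S^3$ for every $k\geq 103$.
\end{abstract}

\maketitle

\section*{Introduction}
The purpose of this note is to prove an existence theorem for {\em second-Chern-Einstein metrics} on compact non-K\"ahler manifolds. These are the Hermitian metrics that are Hermitian-Einstein on the tangent bundle {\em with respect to themselves}. Angella, Calamai and Spotti \cite{acs} showed that the analogous problem for the first Chern-Ricci form leads only to conformally K\"ahler or Chern-Ricci-flat metrics. They singled out the second problem as the one to be understood, and asked which complex manifolds admit solutions. The equation is a quasilinear elliptic system. The Kobayashi-Hitchin correspondence \cite{uy, li-yau} does not solve it, since the metric used to take the trace is also the unknown.

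On compact surfaces, non-K\"ahler solutions occur only on Hopf surfaces \cite{gi}. In higher dimension, the examples we know of come from symmetry or from an explicit ansatz \cite{boothby, podesta, acs, ap}. Those with zero Einstein factor include the Chern-flat manifolds and the elliptic bundle with parallel torsion in \cite{yang}, whose holonomy is smaller than $\mathrm{SU}(3)$. See \cite{bp} for rigidity and non-existence results in this case, and \cite{st} for the related flows. Our results are as follows.

\subsection*{Conifold transitions}
A conifold transition $Y\to X_0\rightsquigarrow X_t$ contracts disjoint rational curves in a Calabi-Yau threefold $Y$ and then smooths the resulting nodes \cite{clemens, friedman86, friedman91}. It is the operation by which, according to Reid \cite{reid}, all Calabi-Yau threefolds should be connected. If $Y$ is simply connected and $b_2(Y)=1$, then $X_t$ is simply connected, its canonical bundle is trivial, and $b_2(X_t)=0$. So $X_t$ has no K\"ahler metric, and one would like to know what becomes of Yau's metric \cite{yau}. We show that it survives as a second-Chern-Einstein metric.

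\begin{thmm}[see Theorem \ref{thm:main}]
Let $Y$ be a simply connected projective threefold with trivial canonical bundle and $b_2(Y)=1$, and let $Y\to X_0\rightsquigarrow X_t$ be a conifold transition. For every small $t\neq0$, there is a Hermitian metric $H_t$ on $X_t$ such that
$$ \Ric^{(1)}(H_t)=\Ric^{(2)}(H_t)=0 . $$
Its Chern connection has holonomy $\mathrm{SU}(3)$. As $t\to0$, the metrics $H_t$ converge to the Ricci-flat K\"ahler metric of $Y$, smoothly away from the contracted curves.
\end{thmm}

\begin{thmm}[see Corollary \ref{cor:sums}]
For every $k\geq103$, the manifold $\#_k(S^3\times S^3)$ has a complex structure with a second-Chern-Einstein metric of Chern holonomy $\mathrm{SU}(3)$.
\end{thmm}

To our knowledge, these are the first compact non-K\"ahler solutions of $\Ric^{(2)}=0$ with full holonomy. The equation $\Ric^{(1)}=0$ alone is scalar, and it is solved on $X_t$ by a conformal change \cite{gip}; see also \cite{stw}. The closest earlier work is by Fu, Li and Yau \cite{fly}, who constructed balanced metrics on $X_t$, and by Collins, Picard and Yau \cite{cpy}, who found a {\em second} metric on $T_{X_t}$ that is Hermitian-Yang-Mills with respect to the balanced one. (For $\#_k(S^3\times S^3)$, the stability of the tangent bundle goes back to \cite{bozhkov}.) In Theorem A, a single metric plays both roles. We do not claim that it is balanced.

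\subsection*{A Liouville theorem}
The metrics of \cite{fly, cpy} are modelled near the nodes on the Candelas-de la Ossa metrics, and so they degenerate to a cone. Ours converge instead to the smooth metric of $Y$, and we use no model metric on the smoothing. We argue by Leray-Schauder degree. The local smoothing of a node is a copy of $\mathrm{SL}(2,\C)$, and it has enough holomorphic tensors for the maximum principle to give rough bounds, uniform in $t$. These bounds still allow a limit of solutions to blow up along the contracted curves. The key step is to exclude this.

\begin{thmm}[see Theorem \ref{thm:liouville}]
Let $H$ be a Hermitian metric on $(\C^2\setminus0)\times\C$, with coordinates $(z,w)$, such that $\det H=1$ and $\Ric^{(2)}(H)=0$. Assume that $H\to I$ as $|z|\to\infty$, uniformly in $w$, that $|dz_1|_H$ and $|dz_2|_H$ are bounded, and that $H\leq N(1+|z|^{-2})I$ for a constant $N$. Then $H=I$.
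\end{thmm}

\section{Preliminaries and notation}

\subsection{Chern-Ricci curvatures}
Let $H$ and $K$ be Hermitian metrics on a complex manifold $X$, and let $\Theta_H$ be the curvature of the Chern connection of $H$. We set $L_K:=K^{i\bar j}\partial_i\partial_{\bar j}$, and we call a function $f$ a {\em subsolution} if $L_Kf\geq0$. The trace $\Lambda_K\Theta_H$ is an $H$-self-adjoint endomorphism of $T_X$. After lowering an index with $H$, it is given by
\begin{equation}\label{eq:curv}
(\Lambda_K\Theta_H)_{k\bar\ell}=-L_KH_{k\bar\ell}+K^{i\bar j}H^{p\bar q}\,\partial_iH_{k\bar q}\,\partial_{\bar j}H_{p\bar\ell}.
\end{equation}
The second Chern-Ricci form $\Ric^{(2)}(H)$ is the $(1,1)$-form associated to $\Lambda_H\Theta_H$. The first one is $\Ric^{(1)}(H)=-\sqrt{-1}\partial\bar\partial\log\det H$. If a holomorphic volume form has constant $H$-length, then it is parallel and $\Ric^{(1)}(H)=0$.

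For metrics $B$ and $H$, we write $H=Bf$, or $f=B^{-1}H$, when $H(\cdot,\cdot)=B(f\cdot,\cdot)$. Metrics induced on $T_X^*$ are denoted by the same letters. The positive constants $c$ and $C$ may change from line to line.

\subsection{Maximum principles}

\begin{lem}\label{lem:max}
Assume that $\Lambda_K\Theta_H+\mu\log(B^{-1}H)=0$ with $\mu\geq0$. Let $V$ be either $T_X$ or $T_X^*$.
\begin{enumerate}
\item[(i)] Every nowhere vanishing local holomorphic section $v$ of $V$ satisfies
$$ L_K\log|v|_H^2\geq\mu\log\big(|v|_H^2/|v|_B^2\big). $$
\item[(ii)] Let $G$ be a smooth metric on $V$, and let $u(x):=\max\{\log|v|_H^2 : v\in V_x,\ |v|_G=1\}$. Suppose that $\psi$ is $C^2$ and that $u-\psi$ has a local maximum at $x$. If $v\in V_x$ realizes $u(x)$, then at $x$
$$ L_K\psi\geq\mu\log\big(|v|_H^2/|v|_B^2\big)+\langle\Lambda_K\Theta_G\,v,v\rangle_G . $$
\end{enumerate}
\end{lem}

\begin{proof}
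The equation is preserved by passing to dual metrics. The Bochner formula gives $L_K\log|v|_H^2\geq-\langle\Lambda_K\Theta_Hv,v\rangle_H/|v|_H^2$, with equality at points where $\nabla v=0$. Take an $H$-orthonormal eigenbasis of $B^{-1}H$, with eigenvalues $f_a$. If $|v|_H=1$, then Jensen's inequality gives
$$ \textstyle\sum_a|v_a|^2\log f_a\geq-\log\sum_a|v_a|^2f_a^{-1}=-\log|v|_B^2 . $$
This proves (i). For (ii), extend $v$ to a holomorphic section which is $G$-parallel at $x$. Then $\log|v|_H^2-\log|v|_G^2-\psi$ has a local maximum at $x$, and we apply $L_K$ to it.
\end{proof}

\subsection{Interior estimates}
The next lemma is the Evans-Krylov argument \cite[Section 17.4]{gt}, \cite[Chapter 2]{siu}, with the metric in place of a Hessian. Estimates of this kind for Hermitian flows appear in \cite{streets, gv}. We write $\B_R$ for a Euclidean ball of radius $R$.

\begin{lem}\label{lem:interior}
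Let $H$ be a $C^2$ metric and $K$ a continuous metric on $\B_1\subset\C^n$, with $N^{-1}I\leq H,K\leq NI$ and $|\Lambda_K\Theta_H|\leq N$. Then $\|H\|_{C^\beta(\B_{3/4})}\leq C$, where $\beta>0$ and $C$ depend only on $n$ and $N$. For every $\gamma<1$, the norm $\|H\|_{C^{1,\gamma}(\B_{1/2})}$ is bounded in terms of $n$, $N$, $\gamma$ and the modulus of continuity of $K$ on $\B_{3/4}$.
\end{lem}

\begin{proof}
By \eqref{eq:curv}, we have $L_K|v|_H^2\geq-C$ for constant unit vectors $v$, and $|L_K\log\det H|\leq C$. By the Krylov-Safonov theorem \cite[Corollary 9.24]{gt}, $\log\det H$ satisfies an interior $C^{\beta'}$ bound for some $\beta'\in(0,1)$.

As in \cite[Lemma 17.13]{gt}, there are finitely many unit vectors $v_j$ such that every Hermitian matrix between $N^{-1}I$ and $NI$ has the form $\sum b_jv_jv_j^*$ with $c\leq b_j\leq C$. The functions $f_j:=|v_j|_H^2$ determine $H$ linearly. For $x,y$ in a small interior ball $\B_{2R}$, the concavity of $\log\det$ gives
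$$ \textstyle\sum_j b_j(y)\big(f_j(x)-f_j(y)\big)\geq\log\det H(x)-\log\det H(y)\geq-CR^{\beta'} . $$
Set $M_j(R):=\sup_{\B_R}f_j$ and $o(R):=\sum_j\mathrm{osc}_{\B_R}f_j$. Choosing $x$ to minimize each $f_j$ in turn, we get
$$ \textstyle o(2R)\leq C\sum_j\big(M_j(2R)-f_j(y)\big)+CR^{\beta'}\qquad\text{for all } y\in\B_R . $$
The weak Harnack inequality \cite[Theorem 9.22]{gt} bounds the $L^p$-mean of $M_j(2R)-f_j$ on $\B_R$ by $C(M_j(2R)-M_j(R)+R^2)$, for some $p>0$. Hence $o(2R)\leq C(o(2R)-o(R)+R^{\beta'})$. Iteration \cite[Lemma 8.23]{gt} gives the H\"older bound.

Suppose next that $\max\,(2/3-|x|)|\nabla H(x)|$ is unbounded along a sequence of such metrics. Rescale at a maximum point, so that $|\nabla H|$ equals $1$ at the origin and is at most $2$ on the unit ball. Then $L_KH$ is bounded by \eqref{eq:curv}, so the $W^{2,p}$-estimates bound $\nabla H$ in $C^\gamma$ near the origin. This is impossible, because the oscillation of the rescaled $H$ tends to zero by the first part. So $\nabla H$ is bounded in the interior, and the $W^{2,p}$-estimates conclude the proof.
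\end{proof}

\subsection{The perturbed Hermitian-Einstein equation}
The following equation is due to Uhlenbeck and Yau \cite{uy}, see also \cite{li-yau}. We include a proof of its solvability, since we need H\"older data and continuous dependence on them. Fix $\alpha\in(0,1)$.

\begin{lem}\label{lem:uy}
Let $X$ be compact. To each pair $(K,B)$ of $C^\alpha$ Hermitian metrics one can assign, continuously, a $C^{2,\alpha}$ metric $H=\mathcal H(K,B)$ such that
\begin{equation}\label{eq:uy}
\Lambda_K\Theta_H+\log(B^{-1}H)=0 .
\end{equation}
The $C^{2,\alpha}$ norms of $H^{\pm1}$ are bounded in terms of the $C^\alpha$ norms of $K^{\pm1}$ and $B^{\pm1}$.
\end{lem}

\begin{proof}
Lemma \ref{lem:max}(ii), with $\psi=0$ and a fixed $G$, bounds any solution from above and from below. Lemma \ref{lem:interior} and the Schauder estimates then give the $C^{2,\alpha}$ bound. They also show that the projection $(K,B,H)\mapsto(K,B)$ from the set of solutions is proper.

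The linearization in $H$ has principal part $-L_K$, so it is Fredholm of index zero. Let $H\xi$ be in its kernel, with $\xi$ an $H$-self-adjoint endomorphism, and put $f=B^{-1}H$. Then $K^{i\bar j}\nabla_{\bar j}\nabla_i\xi=(D\log)_f(f\xi)$. In an $H$-orthonormal eigenbasis of $f$, this gives
$$ \frac12L_K\tr\xi^2\geq\sum_{a,b}f_a\,\frac{\log f_a-\log f_b}{f_a-f_b}\,|\xi_{ab}|^2 , $$
where the coefficient is $1$ if $f_a=f_b$. All the coefficients are positive, so $\xi=0$ by the maximum principle. Thus the projection is a proper local homeomorphism.

The set of solutions is not empty: take $K=H$ smooth and $B=H\exp(\Lambda_H\Theta_H)$. So the projection is a covering of the convex set of all pairs $(K,B)$, and it has a continuous section.
\end{proof}

\section{A Liouville theorem}
We use coordinates $(z,w)$ on $(\C^2\setminus0)\times\C$, and we identify metrics with Hermitian matrices. Theorem C is the case $s=1$ of the next statement.

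\begin{thm}\label{thm:liouville}
Let $s\in[0,1]$. Let $H$ be a smooth metric on $(\C^2\setminus0)\times\C$ such that $\det H=1$ and $\Lambda_K\Theta_H=0$, where $K=H^s$. Assume that:
\begin{enumerate}
\item[(a)] $H\to I$ as $|z|\to\infty$, uniformly in $w$;
\item[(b)] $|dz_1|_H$ and $|dz_2|_H$ are bounded;
\item[(c)] $H\leq N(1+|z|^{-2})I$ for a constant $N$.
\end{enumerate}
Then $H=I$.
\end{thm}

\begin{proof}
Set $\tau:=\log|z|^2$, and let $\phi\geq0$ be the logarithm of the largest eigenvalue of $H$. By Lemma \ref{lem:max}(i), $\log|v|_H^2$ is a subsolution for every constant non-zero vector or covector $v$.

On a shell $\Sigma=\{a\leq\tau\leq b\}$, the metrics $H$ and $K$ are uniformly equivalent to $I$. So $\log(1+|w|^2)-C|z|^2$ is a supersolution there for large $C$, and it tends to $+\infty$ with $|w|$. It follows that subsolutions on $\Sigma$ which are bounded above satisfy the maximum principle.

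\smallskip\noindent{\itshape Step 1: the coefficients of $L_K$.}
Let $\theta$ be a constant unit covector in the span of $dz_1$ and $dz_2$. As $\tau$ is plurisubharmonic, $\log|\theta|_H^2+\varepsilon\tau$ is a subsolution for $\varepsilon>0$. Apply the maximum principle on $\Sigma$. Let first $a\to-\infty$, using (b), then $\varepsilon\to0$, and then $b\to\infty$, using (a). We get $|\theta|_H\leq1$. By Jensen's inequality $|\theta|_K\leq|\theta|_H^s$, and so
\begin{equation}\label{eq:coeff}
e^{-s\phi}\leq|\theta|_K^2\leq1 .
\end{equation}

\smallskip\noindent{\itshape Step 2: barriers.}
For $\nu,\sigma>0$, set
$$ \psi=\psi_{\nu,\sigma}(\tau):=\log\big(\nu^{-1}+\sigma e^{-\nu\tau}\big) . $$
Then $\psi'=e^{-\psi}-\nu<0$ and $\psi''=-e^{-\psi}\psi'$. In terms of the unit covectors
$$ \theta_1=(\bar z_1dz_1+\bar z_2dz_2)/|z|,\qquad\theta_2=(z_1dz_2-z_2dz_1)/|z| , $$
we compute
\begin{equation}\label{eq:barrier}
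|z|^2L_K\psi=\psi''|\theta_1|_K^2+\psi'|\theta_2|_K^2=|\psi'|\,\big(e^{-\psi}|\theta_1|_K^2-|\theta_2|_K^2\big).
\end{equation}
By \eqref{eq:coeff}, we have $L_K\psi\leq0$ wherever $\phi\leq\psi$.

We claim that {\em if $\phi\leq\psi_{\nu,\sigma}$ on $\partial\Sigma$, then $\phi\leq\psi_{\nu,\sigma}$ on $\Sigma$.} Let $\sigma'\geq\sigma$ be the least number such that $\phi\leq\psi_{\nu,\sigma'}$ on $\Sigma$. For each constant unit vector $v$, the function $\log|v|_H^2-\psi_{\nu,\sigma'}$ is a subsolution on $\Sigma$. If $\sigma'>\sigma$, then it is at most $-c$ on $\partial\Sigma$, with $c>0$ independent of $v$. Hence $\phi\leq\psi_{\nu,\sigma'}-c$ on $\Sigma$, against the choice of $\sigma'$. This proves the claim.

\smallskip\noindent{\itshape Step 3: the supremum of $\phi$ on the level sets.}
Let $M(\tau)\geq1$ be the supremum of $e^\phi$ on the level set of $\tau$, and put $m(\tau):=e^\tau(M(\tau)-1)$.

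Fix $b$ and $\nu>1$, and choose $\sigma>0$ with $\nu^{-1}+\sigma e^{-\nu b}=M(b)$. By (c), the claim applies for all sufficiently negative $a$. Therefore
$$ M(\tau)\leq\nu^{-1}+(M(b)-\nu^{-1})\,e^{\nu(b-\tau)}\qquad\text{for }\tau\leq b . $$
Letting $\nu\to1$, we find that $m$ is non-decreasing.

Now fix $a$ and $\nu<1$, and choose $\sigma>0$ with $\sigma e^{-\nu a}=M(a)-\nu$. By (a), the claim applies for all sufficiently large $b$. Therefore
$$ M(\tau)\leq\nu^{-1}+(M(a)-\nu)\,e^{\nu(a-\tau)}\qquad\text{for }\tau\geq a . $$
Letting $\nu\to1$, we find that $m$ is non-increasing. Hence $M=1+\sigma_0e^{-\tau}$ for a constant $\sigma_0\geq0$.

\smallskip\noindent{\itshape Step 4: the equality case.}
Suppose that $\sigma_0>0$, and let $\psi=\psi_{1,\sigma_0}$. By Lemma \ref{lem:interior} and the Schauder estimates, the translates of $H$ in the variable $w$ are precompact in $C^\infty_{\rm loc}$. Their limits satisfy the equation and the inequalities $\phi\leq\psi$, $|\theta|_H\leq1$ and \eqref{eq:coeff}. Passing to such a limit, we can assume that $\log|v|_H^2=\psi$ at some point, for some constant unit vector $v$.

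The strong maximum principle gives $\log|v|_H^2\equiv\psi$, and hence $L_K\psi\equiv0$. Since $\psi>0$, formulas \eqref{eq:coeff} and \eqref{eq:barrier} force
$$ s=1,\qquad|\theta_1|_H^2\equiv1,\qquad|\theta_2|_H^2\equiv e^{-\psi}<1 . $$
At $z=(1,0)$ we have $\theta_1=dz_1$. So the subsolution $\log|dz_1|_H^2\leq0$ attains the value $0$, and it vanishes identically. But at $z=(0,1)$ we have $\theta_2=-dz_1$, a contradiction.

Thus $\sigma_0=0$, that is, $H\leq I$. As $\det H=1$, we conclude that $H=I$.
\end{proof}

\begin{rmk}
The growth condition cannot be dropped. The metric $e^{1/|z|^2}|dz|^2+e^{-2/|z|^2}|dw|^2$ satisfies all the other assumptions.
\end{rmk}

\section{Second-Chern-Einstein metrics on conifold transitions}

\subsection{Conifold transitions}\label{sec:conifold}
From now on, $Y$ is a simply connected projective threefold with trivial canonical bundle and $b_2(Y)=1$, and $g$ is a Ricci-flat K\"ahler metric on it \cite{yau}. Let $E_1,\dots,E_m\subset Y$ be disjoint {\em $(-1,-1)$-curves}, that is, smooth rational curves with normal bundle $\mathcal O(-1)^{\oplus2}$. Set $E:=\bigcup E_i$ and $Y^\circ:=Y\setminus E$. Contracting the curves gives a compact complex space $X_0$ with $m$ nodes.

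\begin{defi}
A \emph{conifold transition} $Y\to X_0\rightsquigarrow X_t$ consists of this contraction and of a proper flat family $\mathcal X\to\Delta$ over a disc, with central fibre $X_0$ and with smooth fibres $X_t$ for $t\neq0$.
\end{defi}

Such a family exists as soon as $\sum\lambda_i[E_i]=0$ in $H_2(Y;\R)$ for some numbers $\lambda_i$, all non-zero \cite{friedman86, tian, kawamata}. Since $b_2(Y)=1$, this holds whenever $m\geq2$. We shrink $\Delta$ when needed.

By versality \cite{ks}, a neighbourhood of the $i$-th node in $\mathcal X$ has the form
$$ \{(Z,t)\;:\;\det Z=\epsilon_i(t),\ |Z|<2\} , $$
where $Z$ is a $2\times2$ complex matrix and $\epsilon_i(0)=0$. Up to transposing $Z$, the map $Y\to X_0$ is given near $E_i$ by the chart
\begin{equation}\label{eq:chart}
Z=\begin{pmatrix}z_1&z_1w\\ z_2&z_2w\end{pmatrix},\qquad E_i=\{z=0\},
\end{equation}
and by its images under the right action of $\mathrm{SU}(2)$. We write $|Z|$ for the continuous function on $\mathcal X$ which is the norm of $Z$ where this is at most $1$, and is $1$ elsewhere.

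Let $\mathcal X^\circ$ be the complement of the nodes in $\mathcal X$. It is a submersion over $\Delta$ with central fibre $Y^\circ$. Convergence of tensors as $t\to0$ is understood in $C^\infty_{\rm loc}(Y^\circ)$, by means of local fibre coordinates on $\mathcal X^\circ$.

We have $H^1(X_0,\mathcal O)=H^1(Y,\mathcal O)=0$. So the holomorphic volume form of $Y$ extends to a nowhere vanishing section $\Omega$ of the relative dualizing sheaf. We call a metric on the fibres {\em normalized} if $|\Omega|=1$, and we scale $\Omega$ so that $g$ is normalized.

Fix a smooth metric $\hat g$ on the relative tangent bundle of $\mathcal X^\circ$ which, for $|Z|<1$, is induced by the Euclidean metric on matrices. Near a node, $\Omega$ is a unit times the residue of $d^4Z/(\det Z-\epsilon_i(t))$. Hence $|\Omega|_{\hat g}$ is comparable to $|Z|^{-1}$. Comparing determinants, we see that every normalized metric $H$ satisfies
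\begin{equation}\label{eq:two-sided}
H\geq c\,\hat g\quad\Longrightarrow\quad H\leq C|Z|^{-2}\hat g ,
\end{equation}
where $C$ depends on $c$ but not on $t$.

We also fix a smooth normalized metric $(g_t)_{t\in\Delta}$ on the relative tangent bundle of $\mathcal X^\circ$ such that
\begin{equation}\label{eq:ref}
g_0=g\qquad\text{and}\qquad g_t\geq c\,\hat g .
\end{equation}
To construct it, note that $g\geq c\hat g$, because $Z$ is holomorphic across $E$. A normalized extension of $g$ satisfies the same inequality, with a smaller $c$, on a neighbourhood of $Y^\circ$ in $\mathcal X^\circ$. The normalized multiple of $\hat g$ satisfies it everywhere. Patch the two {\em dual} metrics with a cut-off function, and normalize. By the concavity of $\log\det$, the normalization can only decrease the dual metric, so the inequality is preserved.

\subsection{A homotopy of equations}
For $s\in[0,1]$, consider the following equation for a trace-free $g_t$-self-adjoint endomorphism $h$ of the tangent bundle:
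\begin{equation}\label{eq:path}\tag{$*_s$}
\Lambda_K\Theta_H+(1-s)h=0,\qquad\text{where } H=g_te^h\text{ and } K=g_te^{sh}.
\end{equation}
The metric $H$ is normalized, and we refer to either $h$ or $H$ as the solution. For $s=1$, the equation is $\Ric^{(2)}(H)=0$. We study it on $X_t$ for $t\neq0$, and on $Y^\circ$ for $t=0$. In the latter case $g$ is a solution for every $s$, and we call a solution {\em admissible} if $H\geq c\hat g$ for some $c>0$.

Lemma \ref{lem:max} applies with $B=g_t$ and $\mu=1-s$. By Lemma \ref{lem:interior}, a local bound on $h$ gives a H\"older bound on $H$, hence on $K$, and hence a $C^{1,\gamma}$ bound on $H$. The Schauder estimates then bound all derivatives. Together with \eqref{eq:two-sided}, this gives the following.

\begin{lem}\label{lem:compact}
Let $t_k\to0$ with $t_k\neq0$, and let $H_k$ solve $(*_{s_k})$ on $X_{t_k}$. Assume that $H_k\geq c\hat g$ with $c$ independent of $k$. Then a subsequence converges to an admissible solution of \eqref{eq:path} on $Y^\circ$, for some $s$.
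\end{lem}

Near a node we have the holomorphic forms $dZ_{ab}$. For $A\in\mathfrak{sl}(2,\C)$, we also have the holomorphic vector fields $AZ$ and $ZA$, which are tangent to the fibres.

\begin{lem}\label{lem:node}
Let $H$ be a solution of \eqref{eq:path}, admissible if $t=0$. Let $D$ be the set $\{0<|Z|\leq r\}$ in the fibre near a node, where $r<1$. If $v$ is one of $dZ_{ab}$, $AZ$, $ZA$, then
$$ \sup_D|v|_H\leq\max\Big\{\sup_{|Z|=r}|v|_H,\ \sup_D|v|_{g_t}\Big\} . $$
In particular, if $|h|\leq1$ on $\{|Z|\geq r\}$, then $H\geq c\hat g$ everywhere, with $c$ independent of $s$ and $t$.
\end{lem}

\begin{proof}
Let $M$ be the right-hand side. By Lemma \ref{lem:max}(i), $\log|v|_H^2$ is a subsolution on $D\cap\{|v|_H>M\}$. If $t\neq0$, then $D$ is compact, and the maximum principle concludes.

If $t=0$, then $|v|_H$ is bounded. For the forms this follows from admissibility. For the vector fields it follows from \eqref{eq:two-sided}, since $|v|_{\hat g}\leq C|Z|$. Now apply the maximum principle to $\log|v|_H^2+\varepsilon\log(|Z|/r)$, whose second term is plurisubharmonic, and let $\varepsilon\to0$.

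The last assertion follows from \eqref{eq:ref} and from $\tr_H\hat g=\sum|dZ_{ab}|_H^2$.
\end{proof}

\subsection{Rigidity on the central fibre}
We now prove that $g$ is isolated among admissible solutions, although these may a priori be singular along $E$.

\begin{prop}\label{prop:isolated}
There are $r,\eta\in(0,1)$ with the following property. For any $s\in[0,1]$, the only admissible solution of \eqref{eq:path} on $Y^\circ$ with $|h|\leq\eta$ on $\{|Z|\geq r\}$ is $h=0$.
\end{prop}

\begin{proof}
Otherwise there are admissible solutions $h_k\not\equiv0$, with parameters $s_k\to s$, that tend to zero uniformly on compact subsets of $Y^\circ$. Let $u_k$ be the largest eigenvalue of $h_k$, so that $0\leq u_k\leq|h_k|\leq3u_k$. Let $d$ be the $g$-distance from $E$. It is comparable to $|Z|$ near $E$.

\smallskip\noindent{\itshape Step 1: a neck estimate.}
Since $\Lambda_g\Theta_g=0$, we have $|\Lambda_{K_k}\Theta_g|\leq C_0u_k$ wherever $u_k\leq1$. Since $E$ has real codimension four, near $E$ we have
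$$ L_g(d^{-1})\leq-cd^{-3},\qquad|\nabla^2(d^{-1})|\leq Cd^{-3},\qquad L_g(d^2)\geq c . $$
So there are $\delta,r_0\in(0,1)$ and $C_1>0$ such that $L_{K_k}(d^{-1})\leq0$ and $C_1L_{K_k}(d^2)>C_0$ wherever $0<d\leq r_0$ and $u_k\leq\delta$.

Suppose that $u_k\leq\lambda$ on $\{\rho\leq d\leq R\}$, where $0<\lambda\leq\delta$ and $0<\rho<R\leq r_0$. The function
$$ \psi:=\lambda\rho/d+\max_{d=R}u_k+C_1\lambda(R^2-d^2) $$
satisfies $L_{K_k}\psi<-C_0\lambda$, and $\psi\geq u_k$ on the boundary. By Lemma \ref{lem:max}(ii) with $G=g$, the difference $u_k-\psi$ has no interior maximum. Therefore
\begin{equation}\label{eq:neck}
u_k\leq\lambda\rho/d+\max_{d=R}u_k+C_1\lambda R^2\qquad\text{on }\{\rho\leq d\leq R\}.
\end{equation}

\smallskip\noindent{\itshape Step 2: $\sup_{Y^\circ}u_k\to0$.}
If not, we can decrease $\delta$ and pass to a subsequence so that $\sup u_k>\delta$. Let $x_k$ maximize $d$ on $\{u_k\geq\delta\}$, and put $\rho_k:=d(x_k)$. Then $\rho_k\to0$. For large $k$, we have $u_k(x_k)=\delta$ and $u_k\leq\delta$ on $\{d\geq\rho_k\}$. We can assume that $x_k\to p\in E$, and that $p$ is the origin of the chart \eqref{eq:chart}.

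Choose a constant $C_2$ such that $\{|Z|\geq C_2\rho_k\}\subset\{d\geq\rho_k\}$. On this set, $H_k$ is uniformly equivalent to $g$. The tensors $dZ_{ab}$, $AZ$ and $ZA$ are smooth on $Y$ near $E$, and $AZ$ vanishes along $E$. So Lemma \ref{lem:node}, with radius $C_2\rho_k$, gives for $|A|\leq1$
$$ |dZ_{ab}|_{H_k}\leq C,\qquad|AZ|_{H_k}\leq C\rho_k,\qquad|ZA|_{H_k}\leq C\qquad\text{on }\{0<|Z|\leq C_2\rho_k\} . $$
In the chart \eqref{eq:chart}, we have $dz_a=dZ_{a1}$ and $AZ=\sum A_{ab}z_b\,\partial_{z_a}$, and $\partial_w$ is one of the fields $ZA$. Moreover, every unit vector of $\C^2$ equals $Az$ for a trace-free $A$ with $|A|\leq C/|z|$. It follows that, on a fixed neighbourhood of $p$,
\begin{equation}\label{eq:rough}
|dz_a|_{H_k}\leq C,\qquad H_k\leq C\big(1+\rho_k^2|z|^{-2}\big)\,g .
\end{equation}

Make a linear change of coordinates $(z,w)\mapsto(Pz,\,aw+\ell(z))$ so that $g=I$ at $p$. This preserves \eqref{eq:rough}, and $d/|z|\to1$ as we approach $p$. Consider the rescaled coefficient matrices
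$$ \tilde H_k(z,w):=H_k\big(\rho_kz,\ w(x_k)+\rho_kw\big) . $$
They solve $(*_{s_k})$ with the zero-order term multiplied by $\rho_k^2$, and the rescaled $g$ tends to $I$. By \eqref{eq:rough} and $\det H_k=\det g$, they are bounded above and below on compact subsets of $(\C^2\setminus0)\times\C$. By Lemma \ref{lem:interior} and the Schauder estimates, a subsequence converges smoothly there. The limit $H$ satisfies $\det H=1$ and $\Lambda_{H^s}\Theta_H=0$, and also conditions (b) and (c) of Theorem \ref{thm:liouville}.

Let $\phi$ be the logarithm of the largest eigenvalue of $H$. Use \eqref{eq:neck} with $\lambda=\delta$ and $\rho=\rho_k$. Letting first $k\to\infty$ and then $R\to0$, we get $\phi\leq\delta/|z|$ for $|z|>1$. So (a) holds too, and Theorem \ref{thm:liouville} gives $H=I$. This is absurd, because $\phi=\delta$ at a point with $|z|=1$, the limit of the rescaled points $x_k$.

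\smallskip\noindent{\itshape Step 3: linearization.}
We now know that $\lambda_k:=\sup u_k>0$ tends to zero. Fix $R\leq r_0$ with $C_1R^2\leq1/2$. Use \eqref{eq:neck} with $\lambda=\lambda_k$, and let $\rho\to0$. This gives $\max_{d\geq R}u_k\geq\lambda_k/2$.

By the interior estimates, $h_k\to0$ in $C^\infty_{\rm loc}(Y^\circ)$. Subtracting the equation for $h=0$, we see that $h_k$ solves a linear elliptic system whose coefficients converge to those of the linearization of \eqref{eq:path} at $0$. Hence a subsequence of $h_k/\lambda_k$ converges to a bounded, trace-free, {\em non-zero} solution $\xi$ on $Y^\circ$ of
$$ \mathcal P\xi-s\mathcal R\xi+(1-s)\xi=0,\qquad\text{where }\mathcal P:=-g^{i\bar j}\nabla_{\bar j}\nabla_i,\quad(\mathcal R\xi)_{k\bar\ell}:=\xi^{i\bar j}(\Theta_g)_{i\bar jk\bar\ell} . $$
Cut-off functions for $\{d\leq\varepsilon\}$ have second derivatives $O(\varepsilon^{-2})$, supported in a set of volume $O(\varepsilon^4)$. So $\xi$ is a weak solution on all of $Y$, and it is therefore smooth.

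View $\xi$ as a real $(1,1)$-form. Since $g$ is K\"ahler and Ricci-flat, the Weitzenb\"ock formula reads $\Delta_{\bar\partial}=\mathcal P-\mathcal R$. The equation becomes
$$ s\,\Delta_{\bar\partial}\xi+(1-s)(\mathcal P+1)\xi=0 . $$
Both $\Delta_{\bar\partial}$ and $\mathcal P$ are non-negative, so $\xi=0$ if $s<1$. If $s=1$, then $\xi$ is harmonic. As $b_2(Y)=1$, it is a multiple of the K\"ahler form, and being trace-free it vanishes again. This contradiction proves the proposition.
\end{proof}

At $s=0$, no smallness assumption is needed.

\begin{lem}\label{lem:start}
For each small $t\neq0$, let $H_t$ be a solution of $(*_0)$ on $X_t$. Then $H_t\to g$ as $t\to0$.
\end{lem}

\begin{proof}
Here $K=g_t$. Apply Lemma \ref{lem:max}(ii) to $V=T^*_{X_t}$, with $G=\hat g$ and $\psi=0$, at a global maximum point. Where $|Z|<1$, the bundle $(V,\hat g)$ is a quotient of a flat bundle, so $\Lambda_K\Theta_G\geq0$. Elsewhere, $\Lambda_K\Theta_G$ is bounded uniformly in $t$. Thus the maximizing covector satisfies $|v|_{H_t}\leq C|v|_{g_t}\leq C$, by \eqref{eq:ref}. This means that $H_t\geq c\hat g$, uniformly in $t$.

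By Lemma \ref{lem:compact}, it remains to show that an admissible solution $h$ of $(*_0)$ on $Y^\circ$ vanishes. By \eqref{eq:two-sided} and \eqref{eq:ref}, its largest eigenvalue satisfies $u\leq C-2\log|Z|$. Take a smooth function on $Y^\circ$ equal to $1/d$ near $E$. Adding a large constant to it, we obtain $\Psi>0$ with $L_g\Psi<\Psi$. For $\varepsilon>0$, the function $u-\varepsilon\Psi$ tends to $-\infty$ along $E$. At its maximum point, Lemma \ref{lem:max}(ii) gives $u\leq\varepsilon L_g\Psi<\varepsilon\Psi$. So $u<\varepsilon\Psi$ everywhere, for every $\varepsilon>0$, and $h=0$.
\end{proof}

\subsection{Existence}

\begin{thm}\label{thm:main}
Let $Y\to X_0\rightsquigarrow X_t$ be a conifold transition as in Section \ref{sec:conifold}. For every small $t\neq0$, there is a Hermitian metric $H_t$ on $X_t$ with $\Ric^{(1)}(H_t)=\Ric^{(2)}(H_t)=0$, whose Chern connection has holonomy $\mathrm{SU}(3)$. Moreover, $H_t\to g$ in $C^\infty_{\rm loc}(Y^\circ)$ as $t\to0$.
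\end{thm}

\begin{proof}
Take $r$ and $\eta$ from Proposition \ref{prop:isolated}. For $t\neq0$, let $\mathcal S_t$ be the set of all $h$ that solve \eqref{eq:path} on $X_t$ for some $s\in[0,1]$ and satisfy $|h|\leq\eta$ on $\{|Z|\geq r\}$.

By Lemmas \ref{lem:node} and \ref{lem:compact}, any sequence $h_k\in\mathcal S_{t_k}$ with $t_k\to0$ has a subsequence converging to an admissible solution on $Y^\circ$. This limit is zero by Proposition \ref{prop:isolated}. Hence the elements of $\mathcal S_t$ converge to zero as $t\to0$. In particular, for small $t$,
\begin{equation}\label{eq:improved}
|h|\leq\eta/2\quad\text{on }\{|Z|\geq r\},\qquad\text{for all } h\in\mathcal S_t .
\end{equation}
By Lemma \ref{lem:start}, for small $t$ every solution of $(*_0)$ belongs to $\mathcal S_t$. Fix $t$ so that both facts hold. By Lemma \ref{lem:node}, \eqref{eq:two-sided} and the interior estimates, there is a constant $N_t$ such that $\|h\|_{C^\alpha}<N_t$ for all $h\in\mathcal S_t$.

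Let $\mathcal B$ be the Banach space of trace-free $g_t$-self-adjoint endomorphisms of class $C^\alpha$. For $\kappa\in\mathcal B$, set $K=g_te^\kappa$, and let $H=\mathcal H(K,K)$ be given by Lemma \ref{lem:uy}. The trace of \eqref{eq:uy} reads $L_K\log|\Omega|_H^2=\log|\Omega|_H^2$, so $H$ is normalized. Thus
$$ \Phi(\kappa):=\log(g_t^{-1}H) $$
defines a continuous compact map $\Phi\colon\mathcal B\to\mathcal B$. If $h=\Phi(sh)$, then $\log(K^{-1}H)=(1-s)h$. So $h$ solves \eqref{eq:path}, and it is smooth by elliptic regularity.

Consider the bounded open set
$$ \mathcal U:=\Big\{h\in\mathcal B\;:\;\max_{|Z|\geq r}|h|<\eta,\quad\|h\|_{C^\alpha}<N_t\Big\} . $$
A solution of $h=\Phi(sh)$ in $\overline{\mathcal U}$ belongs to $\mathcal S_t$. By \eqref{eq:improved} and the choice of $N_t$, it does not lie on $\partial\mathcal U$. Hence the Leray-Schauder degree \cite{ls} of $h\mapsto h-\Phi(sh)$ on $\mathcal U$, with respect to $0$, is independent of $s$. For $s=0$, this map is $h\mapsto h-\Phi(0)$. The element $\Phi(0)$ solves $(*_0)$, so it lies in $\mathcal S_t\subset\mathcal U$, and the degree is $1$.

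We conclude that $(*_1)$ has a solution $h\in\mathcal S_t$. The metric $H_t=g_te^h$ satisfies $\Ric^{(2)}(H_t)=0$. It is normalized, so $\Ric^{(1)}(H_t)=0$ and its holonomy is contained in $\mathrm{SU}(3)$. The convergence $H_t\to g$ was proved above.

Finally, $g$ has holonomy $\mathrm{SU}(3)$ by the decomposition theorem \cite{beauville}. By the Ambrose-Singer theorem, $\mathfrak{su}(3)$ is spanned by finitely many curvature endomorphisms of $g$, transported along paths to a base point. We can move these paths off $E$. Spanning is an open condition, so the same holds for $H_t$ when $t$ is small.
\end{proof}

\subsection{Examples}
Theorem \ref{thm:main} applies to any two or more disjoint $(-1,-1)$-curves on $Y$. Topologically, $X_t$ is obtained from $Y$ by surgery on the spheres $E_i$. So it is simply connected, and
$$ H_2(X_t;\Z)=H_2(Y;\Z)/\langle[E_1],\dots,[E_m]\rangle,\qquad\chi(X_t)=\chi(Y)-2m . $$
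In particular $b_2(X_t)=0$, and $X_t$ is never K\"ahler. The classical case is that of the quintic.

\begin{cor}\label{cor:sums}
For every $k\geq103$, the manifold $\#_k(S^3\times S^3)$ has a complex structure with trivial canonical bundle, and a Hermitian metric with $\Ric^{(1)}=\Ric^{(2)}=0$ and Chern holonomy $\mathrm{SU}(3)$.
\end{cor}

\begin{proof}
By the work of Clemens and Friedman \cite{clemens}, \cite[Section 8]{friedman91}, for every $m\geq2$ there is a smooth quintic $Y\subset\mathbb P^4$ containing $m$ disjoint $(-1,-1)$-curves whose classes generate $H_2(Y;\Z)=\Z$. The resulting $X_t$ is $2$-connected, and $\chi(X_t)=-200-2m$. By \cite{wall}, it is diffeomorphic to $\#_k(S^3\times S^3)$ with $k=101+m$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{rmk}
In the analysis, the assumption $b_2(Y)=1$ enters only at the end of the proof of Proposition \ref{prop:isolated}. For $b_2(Y)>1$, the primitive harmonic $(1,1)$-forms give a finite-dimensional obstruction. A formal computation, which we have not made rigorous, suggests that the square of the limiting K\"ahler class should then be proportional to $\sum_i|\epsilon_i(t)|^{2/3}[E_i]$. It would be interesting to know whether this condition is sufficient, and whether the metrics $H_t$ are unique up to scaling.
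\end{rmk}

\end{document}
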